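\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\w}{\omega}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\BB}{\mathrm{B}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\PGL}{\mathrm{PGL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{qes}[thm]{Question}
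\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Symplectic Torelli groups of non-positive rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Li and Wu computed the symplectic Torelli group of a rational surface of type $\mathbb A$ or $\mathbb D$ when $c_1\cdot[\w]>0$. We drop this hypothesis and find the exact set of forms for which their answer holds. Apart from three explicit sporadic families, it holds if and only if one class, coming from Halphen pencils of index two, has positive area. This decides, for every symplectic rational surface, whether the group of homologically trivial symplectomorphisms is connected.

We also compute the abelianization of the Torelli group for every symplectic form on ten or more blow-ups, and we give a necessary and sufficient condition for squared Dehn twists to generate it. The proofs compare wall-crossing for almost complex structures with the moduli space of blow-ups of the plane.
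\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and problems}

Let $\Symp_h(X,\w)$ be the group of symplectomorphisms acting trivially on homology. Its group of components is the \textbf{symplectic Torelli group}. For rational surfaces it has been studied through spaces of almost complex structures, following Gromov \cite{Gr}, Abreu--McDuff \cite{AM}, Kronheimer \cite{Kr} and McDuff \cite{Mc2}. Seidel \cite{Se} and Evans \cite{Ev} related it to braid groups on del Pezzo surfaces.

A form is \textbf{positive} if $c_1\cdot[\w]>0$, and its \textbf{type} is $\mathbb A$, $\mathbb D$ or $\mathbb E$ according to the root system of its Lagrangian spheres. Our starting point is the following theorem.

\begin{thm}[Li--Li--Wu \cite{LLW}]\label{t:LLW}
The Torelli group of a positive rational surface is trivial in type $\mathbb A$, and is $PB_k(S^2)/\ZZ_2$ in type $\mathbb D_k$.\footnote{This quotient of the pure spherical braid group by its center is the group obtained in \cite[Section 5]{LLW}.} In all types it is generated by squared Dehn twists along Lagrangian spheres.
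\end{thm}

Positivity is automatic on $S^2\times S^2$ and on up to nine blow-ups of $\CP^2$. From ten blow-ups on, it fails on an open set of classes. Two questions arise, the second of which is Donaldson's question for rational surfaces.

\begin{qes}
For which symplectic rational surfaces is the Torelli group the one predicted by its Lagrangian roots? For which of them is it generated by squared Dehn twists?
\end{qes}

The new feature of non-positive forms is that a torus of square $-1$ can lose its area. Shevchishin and Smirnov \cite{SS} discovered that such tori produce symplectic mapping classes, which they called elliptic twists. They studied these on elliptic ruled surfaces; see \cite{Sm} for blow-ups of tori. We answer both questions by finding all the walls given by such tori, and all the homological relations among the corresponding twists.

\subsection{Main results}

Throughout, $X=X_n=\CP^2\#n\overline{\CP^2}$ with $n\ge10$. We identify homology with cohomology and write $(a|b_1,\dots,b_n)=aH-\sum b_iE_i$. Up to diffeomorphism and scale, every symplectic class is \textbf{reduced}:
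\[
u=(1|m_1,\dots,m_n),\qquad m_1\ge\dots\ge m_n>0,\quad m_1+m_2+m_3\le1,\quad u^2>0 .
\]
The Torelli group depends only on $u$, and we denote it by $\Tor(u)$.

The simple roots are $l_0=H-E_1-E_2-E_3$ and $l_i=E_i-E_{i+1}$, and $W$ is their Weyl group. A root $\alpha$ is \textbf{Lagrangian} if $u\cdot\alpha=0$. A \textbf{positive model} of $u$ is a positive reduced class $v$ with the same Lagrangian roots. We will see that $v$ exists, that $\Tor(v)$ does not depend on its choice, and that there is a natural surjection
\[
\rho:\Tor(u)\longrightarrow\Tor(v).
\]

\begin{dfn}\label{d:sporadic}
A reduced class is \textbf{sporadic} if $n\ge11$ and one of the following holds.
\begin{enumerate}[(S1)]
\item $2m_1+2m_2+m_3+\dots+m_{11}\ge4$.
\item $m_2+\dots+m_{11}\ge3$, and $m_1=\dots=m_a\ge m_{a+1}=\dots=m_{11}$ for some $a\in\{1,4,7,10\}$.
\item $m_1+\dots+m_{10}\ge3$, and $\frac13=m_1=\dots=m_a>m_{a+1}=\dots=m_{11}$ for some $3\le a\le8$.
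\end{enumerate}
\end{dfn}

\begin{thm}\label{t:main}
Let $u$ be any reduced class, with positive model $v$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\Tor(u)$ and $\Tor(v)$ are isomorphic.
\item $\rho$ is an isomorphism.
\item $u$ is not sporadic, and
\begin{equation}\label{e:halphen}
2(m_1+\dots+m_9)+m_{10}<6 .
\end{equation}
\end{enumerate}
In particular, $\Symp_h(X,\w)$ is connected if and only if $u$ has type $\mathbb A$ and satisfies \textup{(iii)}. In type $\mathbb D_k$, the Torelli group is $PB_k(S^2)/\ZZ_2$ if and only if \textup{(iii)} holds.
\end{thm}

Positivity reads $m_1+\dots+m_n<3$. Condition (iii) is much weaker: it places no restriction on $m_{12},\dots,m_n$. Each sporadic family contains classes satisfying \eqref{e:halphen}. Examples, up to scale and with exponents denoting repetition, are
\[
(14|5^2,4^9),\qquad(10|3^{11}),\qquad\bigl(3d+3\,\big|\,(d+1)^{9-d},d^{\,d+2}\bigr)\quad(1\le d\le6).
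\]

Our second result holds for all forms. Put
\[
F=3H-E_1-\dots-E_9,\qquad T_m=mF-E_{10}\quad(m\ge1),
\]
so that \eqref{e:halphen} says $u\cdot T_2>0$. A \textbf{torus class} is an element of some orbit $W\cdot T_m$. Let $\mW^+(u)$ consist of the positive Lagrangian roots and the torus classes $A$ with $u\cdot A\le0$. This set is finite.

Let $\Lambda$ be the lattice of tuples $(h_j,e_{ij})$, with $1\le j\le n$ and $1\le i<j$, such that
\[
3h_j\in\ZZ,\qquad h_i-h_j\in\ZZ,\qquad e_{ij}\in\ZZ .
\]
For $A=(a|b_1,\dots,b_n)\in\mW^+(u)$ define an integral linear form on $\Lambda$ by
\begin{equation}\label{e:delta}
\delta_A=\sum_j\Bigl(a\tbinom{b_j+1}{2}-3\tbinom{b_j+1}{3}\Bigr)h_j-\sum_{i<j}\Bigl(b_i\tbinom{b_j+1}{2}-\tbinom{b_j+1}{3}\Bigr)e_{ij}.
\end{equation}
Let $Q(u)$ be the cokernel of the map $\delta=(\delta_A):\Lambda\to\ZZ^{\mW^+(u)}$.

\begin{thm}\label{t:abel}
For every reduced class $u$,
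\[
\Tor(u)^{\mathrm{ab}}\cong
\begin{cases}
Q(u)&\text{if }\ 3(m_1+\dots+m_9)+m_{10}<9,\\
Q(u)\oplus\bigoplus_{\mathbb N}\ZZ&\text{otherwise.}
\end{cases}
\]
\end{thm}

Finally, we settle Donaldson's question for the remaining rational surfaces.

\begin{thm}\label{t:dehn}
$\Tor(u)$ is generated by squared Dehn twists along Lagrangian spheres if and only if \eqref{e:halphen} holds and \textup{(S1)} does not.
\end{thm}

\subsection{Further applications and remarks}

For equal blow-ups the answer is short. For capacities below $1/n$, the whole homotopy type was found in \cite{AKP}.

\begin{cor}\label{c:equal}
Blow up $n\ge10$ balls of equal capacity $c<1/\sqrt n$ in $\CP^2$, where a line has area $1$. Then $\Symp_h$ is connected, except when $n=10$ and $c\ge6/19$, or $n=11$ and $c\ge3/10$. In the first exceptional case, the abelianized Torelli group is $\ZZ\oplus(\ZZ/9)^9$.
\end{cor}

By \cite{BLW}, homologous Lagrangian spheres are Hamiltonian isotopic whenever $\Symp_h$ is connected. Theorem \ref{t:main} therefore gives this uniqueness for all type $\mathbb A$ forms satisfying (iii).

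Two things are not done here. We do not compute $\Tor(v)$ for positive forms of type $\mathbb E$. When (iii) fails, we determine the abelianization of $\Tor(u)$ but not the group itself.

\begin{qes}
If $u\cdot T_3>0$, is the kernel of $\rho$ central?
\end{qes}

\subsection{Outline of the paper}

Section \ref{s:walls} classifies the walls. Section \ref{s:inflation} shows that $\Tor(u)$ is the fundamental group of the complement of finitely many walls of codimension two, and that their meridians are homologically independent. Comparing spaces of almost complex structures by inflation is the method of \cite{Mc2,ALLP,LLW}. Our Proposition \ref{p:inflation} is a version for generic families of the Nakai--Moishezon type theorems of Zhang \cite{Zh}. Section \ref{s:alg} finds the relations among the meridians in algebraic families and proves Theorem \ref{t:abel}. Sections \ref{s:range} and \ref{s:dehn} prove Theorems \ref{t:main} and \ref{t:dehn}.

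\section{The symplectic cone and its walls}\label{s:walls}

\subsection{Roots and positive models}

Let $K=-3H+\sum E_i$. We use the following facts from \cite{LL,LW,KK,Mc1} and \cite[Section 2]{LLW}.
\begin{itemize}
\item The classes of symplectic forms with canonical class $K$ form an open convex cone $C_K$. It is defined by $w^2>0$ and $w\cdot E>0$ for all exceptional classes $E$, and it contains the reduced classes.
\item The homologically trivial diffeomorphism group $G=\Diff_h(X)$ acts transitively on the forms with canonical class $K$ in a given class. The group $W$ is realized by diffeomorphisms.
\item Distinct exceptional classes intersect non-negatively. Each has a genus zero stable representative for every tamed almost complex structure.
\item The class of a symplectic $(-2)$-sphere or of a Lagrangian sphere is a root. Every Lagrangian root is represented by a Lagrangian sphere.
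\end{itemize}
We also use the light cone lemma: a nonzero class $A$ with $A^2\ge0$ that is positive on one element of $C_K$ is positive on all of $C_K$.

Let $u$ be reduced. Since $u^2>0$, some $l_k$ with $k\le8$ is not Lagrangian. The class dual to $l_k$ is $H$, $H-E_1$, $2H-E_1-E_2$ or $3H-E_1-\dots-E_k$, and it has positive Chern number. Adding a large multiple of it to $u$ and rescaling gives a positive model.

Put $r=0$ if $u\cdot l_0>0$. Otherwise let $r$ be the largest index with $m_r=m_3$. Lagrangian roots of nonzero degree involve only $H,E_1,\dots,E_r$.
\begin{itemize}
\item If $r>0$ and $m_1=m_3$, then $m_1=\frac13$ and $r\le8$.
\item If $m_1>m_3$, each positive Lagrangian root is $E_1-E_2$, or is $E_i-E_j$ or $H-E_1-E_i-E_j$ with $2\le i<j$.
\end{itemize}

\subsection{Torus classes}

\begin{lma}\label{l:tori}
The class of an embedded symplectic torus of square $-1$ is a torus class. Every torus class is represented by such a torus for some form.
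\end{lma}

\begin{proof}
Make the torus holomorphic. It is not a component of a genus zero stable curve, so its class is non-negative on all exceptional classes, and hence on their sum $H=(H-E_1-E_2)+E_1+E_2$. The same holds throughout its $W$-orbit. An element of least degree in the orbit can thus be taken with $b_1\ge\dots\ge b_n\ge0$ and $z=a-b_1-b_2-b_3\ge0$. Adjunction gives $\sum b_i=3a+1$ and $\sum b_i^2=a^2+1$. The inequality $\sum b_i^2\le b_1^2+b_2^2+b_3(3a+1-b_1-b_2)$ rearranges to
\[
(a-b_1)(b_1-b_3)+(a-b_2)(b_2-b_3)+az\le b_3-1 .
\]
Since $a\ge a-b_2\ge a-b_1\ge2b_3$, we get $b_1=b_2=b_3=m\ge1$ and $a=3m$. Then $\sum b_i(m-b_i)=m-1$ and $\sum b_i=9m+1$. Each $b_i$ strictly between $0$ and $m$ contributes at least $m-1$ to the first sum. So the class is $T_m$.

Conversely, blow up a point on a smooth fiber of a Halphen pencil of index $m$, and $n-10$ points elsewhere.
\end{proof}

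We have $T_m\cdot l_i\ge0$ for all $i$. By the theory of Coxeter groups, every class in $W\cdot T_m$ is reached from $T_m$ by simple reflections, each of which adds a positive multiple of a simple root. We call such a sequence a \textbf{chain}. For reduced $u$, area does not decrease along a chain. Also $u\cdot T_m$ increases with $m$, because $u\cdot F>0$.

\begin{lma}\label{l:lattice}
Let $A,A'$ be torus classes.
\begin{enumerate}[(1)]
\item $A\cdot E\ge0$ for all exceptional $E$, and $w\cdot A>0$ for all positive $w\in C_K$.
\item If $A\cdot A'<0$, then $A=mF'-E'$ and $A'=m'F'-E'$ for one pair $(F',E')\in W\cdot(F,E_{10})$. For $m\ge2$ this pair is determined by $A$.
\item If $u\cdot A\le0$ and $u\cdot A'\le0$, then $A\cdot A'\le0$.
\end{enumerate}
\end{lma}

\begin{proof}
The first part of (1) was shown above. The second follows from $K+T_m=(m-1)F+\sum_{j>10}E_j$.

For (2), take $A=T_m$ and a chain from $T_{m'}$ to $A'$. As $T_m\cdot T_{m'}=-1$, every reflection in the chain fixes $T_m$. This gives the first claim. For $m\ge2$ the stabilizer of $T_m$ is generated by the reflections in $l_i$ with $i\ne9,10$, which fix $F$ and $E_{10}$.

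For (3), if $A\cdot A'\ge1$ then $(A+A')^2\ge0$. By (1) and the light cone lemma, $u\cdot(A+A')>0$.
\end{proof}

For $|I|=10$ put $T_I=3H-\sum_{i\in I}E_i$. When $n\ge11$, put
\[
S_i=T_{\{1,\dots,11\}\setminus\{i\}}\quad(1\le i\le11),\qquad S_0=S_3+l_0=(4|2,2,1^9).
\]
Thus $S_{11}=T_1$, and (S1) says $u\cdot S_0\le0$.

\begin{lma}\label{l:shape}
Suppose that $u\cdot T_1\le0<u\cdot T_2$ and that \textup{(S1)} fails. Then $r\le10$, and the torus classes in $\mW^+(u)$ form one of the following lists.
\begin{enumerate}
\item[$(\alpha)$] $F-E_j$ for $10\le j\le b$.
\item[$(\beta)$] $S_i$ for $a<i\le11$, where $0\le a\le8$. Here $r\le a$, and $m_a>m_{a+1}$ if $a\ge1$.
\end{enumerate}
\end{lma}

\begin{proof}
All these classes lie in $W\cdot T_1$. A chain that raises the degree first reflects some $T_I$ with $\{1,2,3\}\not\subset I$ in $l_0$. The result has area at least $u\cdot S_0>0$. So the classes are $T_I$ for $I$ in a family $\mI$ that is closed under lowering an index.

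By Lemma \ref{l:lattice}(3), distinct members of $\mI$ share nine elements. Hence $\mI$ does not contain both $\{1,\dots,8,10,11\}$ and $\{1,\dots,9,12\}$. This gives the two lists.

Finally, if $r\ge3$ and $n\ge11$, then $u\cdot S_{\min(r,11)}=u\cdot S_3=u\cdot S_0>0$. This gives both bounds on $r$.
\end{proof}

\subsection{Ordering the walls}

A \textbf{wall class} is a root or a torus class. Wall classes are integral of square $-1$ or $-2$, so their orthogonal hyperplanes are locally finite in $C_K$. For $w\in C_K$, let $\mW(w)$ be the set of wall classes $A$ with $w\cdot A\le0$.

Fix a positive reduced class $v_0$ with no Lagrangian roots and with $m_1<\frac13$. Then $\mW(v_0)$ is the set of negative roots. For reduced $u$ with positive model $v$,
\[
\mW(v_0)\subset\mW(v)\subset\mW(u)=\mW(v_0)\sqcup\mW^+(u),
\]
and $\mW(u)\setminus\mW(v)$ consists of the torus classes in $\mW^+(u)$.

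\begin{lma}\label{l:order}
If $\mW(w_0)\subset\mW(u)$, the difference is a finite set. It can be ordered as $A_1,\dots,A_N$ so that there are $w_k\in C_K$ with $A_k\in\mW(w_k)\subset\mW(w_0)\cup\{A_1,\dots,A_k\}$.
\end{lma}

\begin{proof}
The classes in the difference have walls that meet the segment from $w_0$ to $u$, so there are finitely many. These walls are distinct, since the classes are primitive and positive on $w_0$. Wall classes outside $\mW(u)$ are positive on a fixed neighborhood of the segment. Extend the segment slightly past $u$ and perturb it so that it crosses the walls one at a time. Take $w_k$ just after the $k$-th crossing.
\end{proof}

\section{Inflation and wall-crossing}\label{s:inflation}

\subsection{Spaces of almost complex structures}

Let $\mA$ be the space of almost complex structures tamed by some symplectic form with canonical class $K$. A class is \textbf{$J$-effective} if it is represented by a $J$-cycle, that is, a positive integral sum of irreducible $J$-curves. For $u\in C_K$ define
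\begin{align*}
\mA_u&=\{J\in\mA: J\text{ is tamed by a form of class }u\},\\
\mA^\flat_u&=\{J\in\mA:\text{no class in }\mW(u)\text{ is }J\text{-effective}\}\supset\mA_u .
\end{align*}
Effectivity of a class is a $C^0$-closed condition in $\mA$, by Gromov compactness in the form of \cite{IS}. The genus bound needed there comes from adjunction. Near a structure tamed by $\w$, only the finitely many classes of $\mW(u)\setminus\mW([\w])$ matter. So $\mA_u^\flat$ is $C^0$-open.

For a $G$-invariant open set $\mU\subset\mA$, write $\BB\mU=\mU\times_GEG$. Up to homotopy, a map from a compact manifold $\Sigma$ to $\BB\mU$ is a smooth $X$-bundle over $\Sigma$, with trivialized homology and a smooth family of fiberwise structures in $\mU$. We call this a \textbf{family}.

The space of tame pairs $(\w,J)$ with $[\w]=u$ projects to both of its factors with contractible fibers \cite{Mc2}. Transitivity of $G$ then gives $\BB\mA_u\simeq B\Symp_h(X,\w)$.

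\subsection{Generic families}

Put $d(A)=\frac12(A^2-K\cdot A)$. Let $C$ be an irreducible curve of geometric genus $g$ and arithmetic genus $g+\nu$. It is embedded exactly when $\nu=0$. Its complex index $i(C)$ satisfies
\[
i(C)=d(C)-\nu,\qquad C^2=g+2\nu+i(C)-1 .
\]
Fix finitely many points, and take a generic family over $\Sigma$. Suppose that distinct irreducible curves $C_j$ in one fiber pass through $n_j$ of the points, each point being counted once. Transversality for simple curves \cite[Chapter 3]{MS} gives
\begin{equation}\label{e:generic}
\sum_j\bigl(i(C_j)-n_j\bigr)\ge-\tfrac12\dim\Sigma .
\end{equation}
A curve with $C^2<0$ and $i(C)\ge-1$ is an exceptional sphere, an embedded $(-2)$-sphere, or an embedded $(-1)$-torus. In the last two cases $i(C)=-1$ and the class is a wall class.

Call $J$ \textbf{clean} if all its negative irreducible curves are exceptional spheres. For a wall class $A$, call $J$ \textbf{$A$-clean} if it has an embedded curve of class $A$ and all its other negative curves are exceptional spheres. By \eqref{e:generic}:
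\begin{itemize}
\item generic paths consist of clean structures;
\item in generic families of dimension at most $3$, each structure is clean or $A$-clean for some $A$.
\end{itemize}
Likewise, paths that are generic subject to keeping an embedded curve of class $A$ holomorphic consist of $A$-clean structures.

We record two properties of an $A$-clean $J$. First, every irreducible curve other than the $A$-curve is positive on all of $C_K$. So $J\in\mA_w^\flat$ whenever $w\cdot A>0$. Second, an exceptional class $E$ with $E\cdot A\ge0$ has an embedded representative. Indeed, some component of its stable representative meets $E$ negatively, and this can only be an exceptional sphere of class $E$.

\subsection{Inflation}

We use the tame inflation lemma of McDuff and Buse, as proved in \cite{CPP}. If $J$ is tamed in class $w$ and $C$ is an embedded $J$-curve, then $J$ is tamed in class $w+tC$ for all $t\ge0$ with $(w+tC)\cdot C>0$.

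\begin{prp}\label{p:inflation}
Every family in $\mA^\flat_u$ of dimension at most $2$ has an arbitrarily small perturbation lying in $\mA_u$. Hence $\BB\mA_u^\flat$ is connected and $\pi_1(\BB\mA^\flat_u)=\Tor(u)$.
\end{prp}

\begin{proof}
Both conditions are open. So it suffices to treat a small compact piece of the parameter space, over which the bundle is trivial and one form $\w$ tames all the structures.

Write $u=\epsilon[\w]+\sum a_iU_i$, with $\epsilon,a_i>0$ and with rational classes $U_i\in C_K$ close to $u$. By local finiteness, every wall class that is positive on $u$ is positive on each $U_i$. Thus, in a generic family in $\mA_u^\flat$, each $U_i$ is positive on every curve. The tame cone of $J$ is convex. It is therefore enough to show that it contains $[\w]+tU_i$ for all $t\ge0$.

Let $A$ be a large multiple of $U_i$ lying in $6H_2(X;\ZZ)$, with $d(A)\ge2$ and $[\w]\cdot(K-A)<0$. By Seiberg--Witten wall-crossing and Taubes' theorem, every $\w$-tame $J$ has a cycle of class $A$ through any $d(A)$ points \cite{Ta,LL}, \cite[Section 2]{Zh}. Fix two disjoint sets of $d(A)$ points, and make the family generic for their union.

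Let $\Theta=\sum k_jC_j$ be such a cycle through one of the sets. Put $\Theta'=\sum C_j$ and $R=\Theta-\Theta'$. Then
\[
d(A)-d(\Theta')=\tfrac12R\cdot(A+\Theta'-K).
\]
We have $C_j\cdot A\ge6$ and $C_j\cdot(\Theta'-K)\ge2d(C_j)\ge-2$. So this difference is at least $2$ unless $R=0$. On the other hand, \eqref{e:generic} reads
\[
d(A)-d(\Theta')+\sum_{j<k}C_j\cdot C_k+\sum_j\nu(C_j)\le1 .
\]
Hence $R=0$.

If some component is singular, then the components are disjoint. They all have $C_j^2=A\cdot C_j>0$, so there is only one, as $b^+=1$. This curve has index $d(A)-1$. By \eqref{e:generic}, this cannot happen for both sets of points, whether the two curves are equal or distinct.

Thus each $J$ in the family has embedded curves $C_j$ with $\sum C_j=A$. Take $0<\eta<\frac12\min_j[\w]\cdot C_j$ and inflate by $\eta$ along each $C_j$ in turn. This is allowed because $C_j^2\ge-2$ and $C_j\cdot C_k\ge0$. One round adds $\eta A$ and increases the area of every $C_j$. So it can be repeated indefinitely.
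\end{proof}

The inclusion $\mA_u^\flat\subset\mA_v^\flat$ now defines $\rho$, up to conjugation. The space $\mA_v^\flat$ is the same for all positive models $v$.

\subsection{Crossing one wall}

Suppose $J$ has an embedded curve $C$ in a wall class $A$. Since $C^2<0$, it is the only $J$-cycle in its class. By Gromov compactness and adjunction, any cycle of class $A$ for a nearby structure is an embedded curve close to $C$. The normal operator of $C$ has negative degree, so it is injective \cite{HLS}. Its two-dimensional cokernel is oriented by deforming the operator to a complex linear one.

Near $J$, therefore, the locus where $A$ is effective is a cooriented submanifold $\mD_A$ of codimension $2$. A small positively transverse disc is a \textbf{meridian disc}, and its boundary is a \textbf{meridian}. For tori, meridians are the elliptic twists of \cite{SS}.

Let $\mC_A$ be the set of pairs $(\w,C)$, with $C$ a connected embedded $\w$-symplectic surface of class $A$, modulo deformation and the action of $G$. Here $\w$ has canonical class $K$, and its cohomology class may vary. The set $\mC_A$ is countable.

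In the setting of Lemma \ref{l:order}, put
\[
\mU_k=\mA^\flat_{w_0}\cap\dots\cap\mA^\flat_{w_k}=\{J\in\mA_{w_0}^\flat:A_1,\dots,A_k\text{ are not effective}\},\qquad B_k=\BB\mU_k .
\]
Then $B_N=\BB\mA_u^\flat$.

\begin{prp}\label{p:cross}
\begin{enumerate}[(1)]
\item The map $\pi_1(B_k)\to\pi_1(B_{k-1})$ is onto. Its kernel is normally generated by any set of meridians, at points of $\mD_{A_k}\cap\mU_{k-1}$, that represents every element of $\mC_{A_k}$.
\item The corresponding meridian discs, one for each element, form a basis of $H_2(B_{k-1},B_k)$.
\item $H_3(B_{k-1},B_k)$ is generated by thin normal disc bundles over loops of $A_k$-clean structures.
\end{enumerate}
\end{prp}

\begin{proof}
Write $A=A_k$. Clean structures lie in $\mU_N$, and $A$-clean structures lie in $\mU_{k-1}$. If $J\in\mU_{k-1}$ is $A'$-clean with $A'\ne A$, then $w_j\cdot A'>0$ for all $j\le k$, so $J\in\mU_k$.

Consequently, a generic family in $\mU_{k-1}$ of dimension at most $3$ leaves $\mU_k$ exactly at its $A$-clean members. These form a closed set, which is a transverse intersection with $\mD_A$.

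Every element of $\mC_A$ is realized by an $A$-clean structure. Two points of $\mD_A\cap\mU_{k-1}$ that give the same element can be perturbed to $A$-clean ones and then joined, modulo $G$, by a path of $A$-clean structures. Meridian discs can be carried along this path.

The three statements now follow by general position, since homology agrees with oriented bordism in degrees at most $3$. Independence in (2) follows by counting signed intersections separately for each element of $\mC_A$.
\end{proof}

\begin{lma}\label{l:classes}
$\mC_A$ has one element if $A$ is a root or lies in $W\cdot T_1$ or $W\cdot T_2$. It is infinite if $A\in W\cdot T_3$.
\end{lma}

\begin{proof}
For the first claim we may take $A=l_0$, $T_1$ or $T_2$. An $A$-clean structure has embedded curves $E_1,\dots,E_n$. After a small deformation, $C$ meets them transversally, along fibers of their standard neighborhoods. Blowing down gives a symplectic curve in $\CP^2$ with $n$ marked points. It is a line, a smooth cubic, or a sextic of genus one with nine positive nodes. By shrinking the balls, one sees that the element of $\mC_A$ depends only on the symplectic isotopy class of this marked curve.

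The unmarked curve is unique up to isotopy, by Gromov \cite{Gr}, Sikorav \cite{Si} and Shevchishin \cite{Sh} respectively. The last result says that nodal symplectic surfaces in $\CP^2$ of given degree and given genus $g\le4$ are symplectically isotopic. Marked points other than nodes can be moved freely. The sextic may be taken to be a general member of a Halphen pencil of index two. All labelings of its nodes are isotopic, because the ordered base points of such pencils form an irreducible variety that is invariant under permutations.

For $T_3$, take a product neighborhood $S^1\times S^1\times D^2$ of a smooth fiber of a rational elliptic surface $X_9$. For $k$ prime to $3$, the closure of the $3$-braid $\beta=(\sigma_1\sigma_2^{-1})^k$ is connected. Its product with $S^1$ is a symplectic torus $C_k$ of class $3F$. The complement of the fiber is simply connected, so
\[
\pi_1(X_9\setminus C_k)=\langle x_1,x_2,x_3\mid x_1x_2x_3=1,\ \beta(x_i)=x_i\rangle .
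\]
Let $p\equiv1\pmod3$ be prime and let $\zeta\in\mathbb F_p$ have order $3$. We count the representations sending each $x_i$ to an affine map $z\mapsto\zeta z+a_i$ of $\mathbb F_p$. They correspond to the $\beta$-fixed vectors in the plane $a_1+\zeta a_2+\zeta^2a_3=0$.

The generator $\sigma_i$ replaces $(a_i,a_{i+1})$ by $((1-\zeta)a_i+\zeta a_{i+1},a_i)$. On the plane, both generators fix $(1,1,1)$ and have determinant $-\zeta$. They differ on $(1,\zeta,\zeta^2)$. So $\sigma_1\sigma_2^{-1}$ is a nontrivial transvection, and the count is $p^2$ if $p\mid k$ and $p$ otherwise.

Now blow up one point on $C_k$ and $n-10$ points off it. For $T_3$-clean structures, the fundamental group of the complement of $C\cup E_{10}$, with its meridian of $C$, is a deformation invariant. It equals the group above. Distinct primes $k\equiv1\pmod3$ thus give distinct elements of $\mC_{T_3}$.
\end{proof}

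\begin{rmk}
Braided symplectic tori are due to Fintushel--Stern \cite{FS}; see also Etg\"u--Park \cite{EP}. The statement in \cite{EP} includes the class $2F$ on $X_9$. That case is at odds with the consequence of \cite{Sh} drawn above, and we do not use it. The case $T_2$ of Lemma \ref{l:classes} is not needed for Theorems \ref{t:main} and \ref{t:dehn}. It serves only to exclude an additional free summand in Theorem \ref{t:abel} when $u\cdot T_2\le0<u\cdot T_3$.
\end{rmk}

\subsection{Independence of the meridians}

The walls of $T_m$ for different $m$ accumulate on one another through multiple covers. The next result shows that this creates no relations in homology.

\begin{prp}\label{p:free}
Let $u$ be reduced and take $w_0=v_0$. For each $k$, the sequence
\[
0\to H_2(B_k,B_N)\to H_2(B_{k-1},B_N)\to H_2(B_{k-1},B_k)\to0
\]
is exact. Hence $H_2(B_0,B_N)$ is free, and any lifts of the bases in Proposition \ref{p:cross}(2) form a basis.
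\end{prp}

\begin{proof}
Since $H_1(B_k,B_N)=0$, we must show that $H_3(B_{k-1},B_k)\to H_2(B_k,B_N)$ vanishes. Put $A=A_k$, and let $J_t$ be a loop of $A$-clean structures with curves $C=C_t$. We will homotope the loop in $\mD_A\cap\mU_{k-1}$ so that the boundary of a thin normal disc bundle lies in $B_N$.

\emph{Step 1: the classes that matter.} Suppose $A'\in\mW^+(u)$ is $J_t$-effective. Write $A'=aA+R$, where the cycle $R$ does not contain $C$. Then $R$ is zero or positive on $C_K$, so $a\ge1$. If $A$ is a root, then $u\cdot A=0$ forces $R=0$ and $A'=A$.

Let $A$ be a torus class. For a positive model $v$ we have $v\cdot A'\ge v\cdot A>0$, so $A'$ is a torus class too. It meets exceptional spheres non-negatively. Being effective, it also meets curves of non-negative square non-negatively. Hence $A'\cdot R\ge0$, and so $A'\cdot A<0$. By Lemma \ref{l:lattice}(2), $A=mF'-E'$ and $A'=m'F'-E'$, with $m'\ge m$.

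List the pairs $(F_i',E_i')$ that occur in this way with $m'>m$, and let $M$ bound the values of $m'$. All the other classes of $\mW(u)\setminus\{A\}$ remain ineffective $C^0$-near the loop. If the list is empty, we are done.

If the list has more than one pair, then $m=1$. In that case Lemma \ref{l:lattice}(3) gives $E_i'\cdot E_j'=(A+F_i')\cdot(A+F_j')\le0$. So the $E_i'$ are disjoint embedded $J_t$-spheres, each meeting $C$ transversally in one point $q_i$.

\emph{Step 2: a model near the curves.} We modify $J_t$ by a $C^0$-small homotopy that keeps these curves holomorphic. First make it constant near each $q_i$, in coordinates whose axes are the two branches. Then use tubular neighborhoods to make it agree, near $C\cup\bigcup E_i'$, with a plumbing of holomorphic line bundles.

Let $L$ be the normal bundle of $C$. Its $\bar\partial$-operator may be varied freely away from the $q_i$, since this does not change $J_t$ along $C$. Each $L_i=L(q_i)$ has degree zero. A generic loop avoids finitely many points of $\operatorname{Pic}^0(C)$, so we may assume that
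\begin{equation}\label{e:nontorsion}
L_i^{\,j}\text{ is nontrivial for all }t\text{ and all }1\le j\le M .
\end{equation}

Choose $L$-valued $(0,1)$-forms $\gamma_t$, supported away from the $q_i$, that generate $H^1(C,L)\cong\CC$. For small $\tau\in\CC$, deform $L$ to the affine bundle whose holomorphic sections solve $\bar\partial\xi=\tau\gamma_t$, and cut off this deformation away from $C$. The resulting structures $J_{t,\tau}$ form normal discs to $\mD_A$. They are integrable on a fixed neighborhood of the curves and are unchanged near the $E_i'$.

\emph{Step 3: no class $m'F_i'-E_i'$ with $m'\le M$ is effective for small $\tau\ne0$.} Contract $E_i'$ to a point $p$. The image $\bar C$ of $C$ passes through $p$, has class $mF_i'$, and has normal bundle $L_i$. By \eqref{e:nontorsion}, $H^0(L_i)=H^1(L_i)=0$, so $\bar C$ deforms to a nearby curve $\bar C_\tau$. For $\tau\ne0$ this curve misses $p$, because $A$ is not effective.

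Suppose the claim fails along a sequence $\tau\to0$, with $t$ converging. We then have cycles of class $m'F_i'$ through $p$. Since $\bar C_\tau^2=0$, each of their components equals $\bar C_\tau$ or is disjoint from it. Let $\Theta_\tau$ be the connected component of the cycle that contains $p$. It is disjoint from $\bar C_\tau$.

A subsequence of the $\Theta_\tau$ converges to a connected cycle through $p$ whose components all have zero intersection with $\bar C$. This limit is $e\bar C$ with $1\le e\le M$. So $\Theta_\tau$ eventually lies in the integrable neighborhood.

In holomorphic charts adapted to $\bar C_\tau$, the cycle $\Theta_\tau$ is cut out by Weierstrass polynomials of degree $e$. Rescale the normal coordinate by the maximal distance of $\Theta_\tau$ from $\bar C_\tau$. The rescaled charts converge to the total space of $L_i$, and the coefficients remain bounded. By Montel's theorem we obtain a compact curve of degree $e$ in $L_i$ that is not supported on the zero section. Its coefficients are sections of $L_i,\dots,L_i^{\,e}$, not all zero. This contradicts \eqref{e:nontorsion}.
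\end{proof}

\section{Algebraic families and the abelianization}\label{s:alg}

In this section $u$ is reduced and $w_0=v_0$.

\subsection{The space of iterated blow-ups}

Let $\mP$ be the smooth projective variety of sequences $(p_1,\dots,p_n)$, where $p_j$ is a point of the blow-up of $\CP^2$ at $p_1,\dots,p_{j-1}$. Put $\mM=\mP\times_{\PGL_3}E\PGL_3$. Each surface in the family is K\"ahler in a class $(1|\epsilon_1,\dots,\epsilon_n)$ with $1\gg\epsilon_1\gg\dots\gg\epsilon_n$. This gives a map $\mM\to B_0$.

Let $h_j\in H^2(\mM;\mathbb Q)$ be the pullback by $p_j$ of $-\frac13$ times the vertical canonical class of the $\CP^2$-bundle. Let $e_{ij}$ be the pullback by $p_j$ of the total transform $E_i$. The space $\mM$ is an iterated bundle over $B\PGL_3$ with fibers $X_0,\dots,X_{n-1}$. So it is simply connected, and these coordinates identify $\pi_2(\mM)=H_2(\mM)$ with $\Lambda$. The fractional values of $h_j$ come from $\pi_2(B\PGL_3)=\ZZ/3$.

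\begin{lma}\label{l:base}
$B_0$ is simply connected, and $H_2(\mM)\to H_2(B_0)$ is onto.
\end{lma}

\begin{proof}
By Proposition \ref{p:inflation}, a family in $B_0$ over $S^1$ or $S^2$ can be given fiberwise symplectic forms of class $v_0$. An exceptional class of minimal area is embedded for every tame structure \cite[Lemma 1.2]{Pi}. So we can blow down $E_n,\dots,E_1$ in the family. For the last step, $E_1$ is always embedded because $m_1<\frac12$. The remaining bundle has structure group $\Symp(\CP^2)\simeq PU(3)$ \cite{Gr}.

Now shrink the balls, the last one first. By induction on the number of balls, the family deforms to a family of complex blow-ups along sections, with K\"ahler forms. Throughout this deformation the classes can be kept positive and in the interior of the reduced cone. The family is thus homotopic in $B_0$ to one coming from $\mM$.
\end{proof}

For $A\in\mW^+(u)$ we have $\chi(A)=h^2(A)=0$ on every surface of $\mP$. So the locus $Z_A\subset\mP$ where $A$ is effective is the zero set of the canonical section $\det_A$ of the inverse determinant of cohomology.

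The class of this line bundle is $\delta_A$. Indeed, imposing multiplicity $b$ at $p_j$ on a line bundle $L$ has quotient filtered by the bundles $\operatorname{Sym}^kT^*\otimes L$ with $0\le k<b$. This contributes $\binom{b+1}2L+\binom{b+1}3K$, where
\[
L=ah_j-\sum_{i<j}b_ie_{ij},\qquad K=-3h_j+\sum_{i<j}e_{ij}.
\]
Multiplicity $-1$ contributes nothing. With our normalization of $h_j$, the sections of $\mathcal O(a)$ on the $\CP^2$-bundle contribute nothing either. Summing over $j$ gives \eqref{e:delta}. In particular,
\begin{equation}\label{e:values}
\delta_{E_i-E_j}=e_{ij},\qquad \delta_{T_I}=3\sum_{j\in I}h_j-\sum_{\substack{i<j\\ i,j\in I}}e_{ij}.
\end{equation}

\begin{lma}\label{l:components}
Let $A\in\mW^+(u)$.
\begin{enumerate}[(1)]
\item If $A$ is a root, then $Z_A$ is a prime divisor. Its general surface has a smooth curve of class $A$, and $\det_A$ vanishes simply along it.
\item If $A$ is a torus class, one can write $A=mF'-E'$ with $(F',E')\in W\cdot(F,E_{10})$, and $Z_A=Y_1\cup\dots\cup Y_m$ with $Y_d$ prime divisors. The general surface on $Y_d$ has a smooth curve of class $dF'-E'$, and $\det_{dF'-E'}$ vanishes simply along $Y_d$.
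\end{enumerate}
\end{lma}

\begin{proof}
For roots these are the classical divisors. They are given by the conditions that $p_j$ lies on $E_i$, that three points are collinear, that six lie on a conic, or that eight lie on a cubic singular at one of them.

\emph{The class $T_m$.} A dimension count shows that, outside codimension two, the blow-up of the first nine points has a unique anticanonical curve $C$, and that $C$ is irreducible. Let $L=\mathcal O_C(F)$. Use the sequences
\[
0\to\mathcal O((k-1)F)\to\mathcal O(kF)\to L^k\to0 .
\]
They show that $T_m$ is effective exactly when $p_{10}\in C$, or when $L$ has order $d$ with $2\le d\le m$.

The first condition defines $Y_1$, and $\det_{T_1}$ vanishes simply as $p_{10}$ leaves $C$. The second defines $Y_d$. On it, $C$ is generically smooth and $|dF|$ is a Halphen pencil. The divisor $Y_d$ is irreducible, since the monodromy of smooth cubics is transitive on points of order $d$. Near a general point of $Y_d$, the section $\det_{T_d}$ is a unit times the determinant of the cohomology of $L^d$. This vanishes simply as $L$ moves in $\operatorname{Pic}^0(C)$.

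We will need that a very general surface on any of these divisors has no $(-2)$-curve $\beta$ with $\beta\cdot T_m=1$. For such a curve, $b_j=\beta\cdot E_j\ge0$ when $j\ge10$, and $K\cdot\beta=0$ gives
\[
1=\beta\cdot T_m=(m-1)b_{10}+m\sum_{j>10}b_j .
\]
So $\beta$ is the strict transform of a $(-1)$-curve on $X_9$ through $p_{10}$, or of a $(-1)$-curve on $X_{10}$ through some $p_j$ with $j>10$. This is impossible, since that point is very general on the surface or on the genus one curve $C$.

\emph{General torus classes.} Take a chain from $T_m$ to $A$. All its members lie in $\mW^+(u)$. A step from $A'$ to $A''=A'+kl$ has $A'\cdot A''=k^2-1$, so $k=A'\cdot l=1$ by Lemma \ref{l:lattice}(3).

Let $Y_l$ be the prime divisor on which the simple root $l$ is effective. Away from $Y_l$ and a set of codimension two, changing the basis by the reflection in $l$ gives a new blow-down structure on the same surface. It exchanges two points or performs a quadratic transformation. This is an automorphism of an open substack of $[\mP/\PGL_3]$. It permutes the invariant prime divisors other than $Y_l$, and it carries $\det_{A'}$ to $\det_{A''}$.

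Suppose inductively that the components of $Z_{A'}$ arise in this way from those of $Z_{T_m}$. None of them is $Y_l$, by the statement about $(-2)$-curves above. At a general point of $Y_l$ the class $l$ is an irreducible curve and $A''\cdot l=-1$. Hence $h^0(A'')=h^0(A')=0$ there. So the components of $Z_{A''}$ are exactly the images of those of $Z_{A'}$, and they inherit the stated properties.
\end{proof}

Suppose $\det_A$ vanishes simply along a holomorphic disc, at a point where $A$ is a smooth curve. Then this curve does not deform to first order along the disc. So the disc is a meridian disc for $\mD_A$.

\subsection{Proof of Theorem \ref{t:abel}}

Let $\mY$ be the set of components of $\bigcup Z_A$, taken over $A\in\mW^+(u)$. Let $\mP_u$ and $\mM_u$ be the complements of this union. Then $\mM_u$ maps to $B_N$, and $H_2(\mM,\mM_u)=\ZZ^{\mY}$ has a basis of discs $D_Y$ transverse to the components. There are two homomorphisms
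\[
\phi:\ZZ^\mY\to H_2(B_0,B_N),\qquad\psi:\ZZ^\mY\to\ZZ^{\mW^+(u)},\quad\psi(D_Y)=(\operatorname{ord}_Y{\det}_A)_A .
\]
If $\iota:\Lambda\to\ZZ^\mY$ is the natural map, then $\delta=\psi\iota$.

For $Y\in\mY$, let $k=k(Y)$ be the least index with $Y\subset Z_{A_k}$. If $A_k=mF'-E'$, then the classes $dF'-E'$ with $d<m$ precede $A_k$, since $w_k\cdot F'>0$. So $Y$ is the component $Y_m$ of Lemma \ref{l:components}. In all cases $k(Y)$ determines $Y$, and $D_Y$ is a meridian disc of $\mD_{A_k}$ lying in $B_{k-1}$.

By Proposition \ref{p:free}, the classes $\phi(D_Y)$ are part of a basis of $H_2(B_0,B_N)$. The vectors $\psi(D_Y)$ are in echelon form with pivots $1$, so they are part of a basis too. Put $Q'=\operatorname{coker}\iota$ and $c=\sum_k|\mC_{A_k}|$. By Lemma \ref{l:base} and the exact sequence of the pair $(B_0,B_N)$,
\[
\Tor(u)^{\mathrm{ab}}=\operatorname{coker}(\phi\iota)\cong Q'\oplus\ZZ^{\,c-|\mY|},\qquad Q(u)\cong Q'\oplus\ZZ^{\,N-|\mY|}.
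\]
Every $\mC_{A_k}$ is nonempty, so
\begin{equation}\label{e:ab}
\Tor(u)^{\mathrm{ab}}\cong Q(u)\oplus\ZZ^{\,c-N}.
\end{equation}
Here an infinite exponent means a direct sum.

If $u\cdot T_3>0$, each $A_k$ is a root or lies in $W\cdot T_1\cup W\cdot T_2$. Then $c=N$ by Lemma \ref{l:classes}. If $u\cdot T_3\le0$, the same lemma shows that $c$ is countably infinite. \qed

\section{The range of the positive answer}\label{s:range}

\subsection{Necessity}\label{s:nec}

Let $\Lambda_u\subset\Lambda$ be the common kernel of the $\delta_\alpha$, for $\alpha$ a positive Lagrangian root. The kernel of the surjection $Q(u)\to Q(v)$ is the cokernel of the map $(\delta_A)$ on $\Lambda_u$, where $A$ runs over the torus classes of $\mW^+(u)$.

Suppose (iii) fails. We show that this kernel is nonzero. In each case we give a combination of the $\delta_A$, with a coefficient $1$, whose values on $\Lambda_u$ have a common factor.

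If $u\cdot T_2\le0$, then $T_1,T_2\in\mW^+(u)$, and
\begin{equation}\label{e:three}
\delta_{T_2}-2\delta_{T_1}=3\Bigl(3\sum_{j\le9}h_j-\sum_{i<j\le9}e_{ij}\Bigr)\equiv0\pmod3 .
\end{equation}

In case (S1), the classes $S_0,S_3,\dots,S_{11}$ lie in $\mW^+(u)$. With $3\le k<l\le11$ in the sums,
\[
\delta_{S_0}+\sum_{i=3}^{11}\delta_{S_i}=36(h_1+h_2)+28\sum h_k-14e_{12}-10\sum(e_{1k}+e_{2k})-8\sum e_{kl}.
\]
This is even, since the sum of the nine $h_k$ is an integer.

In case (S2), all of $S_1,\dots,S_{11}$ lie in $\mW^+(u)$. Put $\epsilon_i=1$ for $i\le a$ and $\epsilon_i=-1$ for $a<i\le11$. Then $s=\sum\epsilon_i=2a-11$ is divisible by $3$, and
\[
\sum_i\epsilon_i\delta_{S_i}=\sum_j(s-\epsilon_j)\,3h_j-\sum_{j<k}(s-\epsilon_j-\epsilon_k)e_{jk}.
\]
The integers $3h_j$ are congruent modulo $3$, so the first sum is congruent to $10s\cdot3h_1\equiv0$. On $\Lambda_u$ we have $e_{jk}=0$ whenever $\epsilon_j=\epsilon_k$. So the second sum is divisible by $3$ as well.

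In case (S3), the $S_i$ with $i>a$ lie in $\mW^+(u)$. On $\Lambda_u$ we have $e_{jk}=0$ for $j<k\le a$ and for $a<j<k\le11$. The roots $H-E_i-E_j-E_k$ with indices at most $a$ then give $h_i+h_j+h_k=0$. Hence $\sum_{j\le a}h_j=0$, and
\[
\sum_{i>a}\delta_{S_i}=(10-a)\Bigl(\sum_{a<k\le11}3h_k-\sum_{j\le a<k\le11}e_{jk}\Bigr)\equiv0\pmod{10-a}.
\]

So $Q(v)=\Tor(v)^{\mathrm{ab}}$ is a proper quotient of $Q(u)$, and by \eqref{e:ab} a proper quotient of $\Tor(u)^{\mathrm{ab}}$. Finitely generated abelian groups are Hopfian. Hence $\Tor(u)\not\cong\Tor(v)$, which proves that (i) implies (iii).

\subsection{Centrality of the algebraic meridians}

For the converse we must kill the meridians in a non-abelian group. Assume the hypotheses of Lemma \ref{l:shape}. Let $\mu_I\in\pi_1(\mP_u)$ be a meridian of the prime divisor $Z_{T_I}$, for $T_I\in\mW^+(u)$.

\begin{lma}\label{l:central}
Each $\mu_I$ is central.
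\end{lma}

\begin{proof}
Let $j=\max I\ge10$. Restrict to configurations of distinct points and forget $p_j$. Over a Zariski open subset of the base, this is a topologically locally trivial fibration. Its fiber $Y$ is the complement in $\CP^2$ of the other points and of the following curves:
\begin{itemize}
\item the cubic $C$ through the nine points indexed by $I\setminus\{j\}$;
\item in case $(\beta)$, some further cubics, each missing a different one of those nine points and passing through the other eight;
\item if $r=j=10$, some lines $p_1p_k$ with $2\le k\le9$.
\end{itemize}

Blow up the nine points. For a general configuration, the further cubics, the lines and the nine exceptional curves each meet $C$ once, transversally. The group law on $C$ shows that these intersection points are distinct.

Configurations for which the normal bundle of $C$ has some finite order $d\ge2$ are Zariski dense. So we may choose one that has all the above general properties. The blow-up then carries an elliptic fibration whose only multiple fiber is $dC$, and the other deleted curves are horizontal.

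Thus $Y$ maps to $\CC$ with connected general fiber, and every fiber has a reduced point. By Nori's lemma \cite[Lemma 1.5]{No}, the fundamental group of a general fiber surjects onto $\pi_1(Y)$. We may take this fiber inside a tubular neighborhood of $C$. The part of $Y$ in that neighborhood is a punctured disc bundle over a punctured copy of $C$, and the meridian of $C$ is central in its fundamental group. So the meridian is central in $\pi_1(Y)$.

It is therefore the only meridian of $C$ in $\pi_1(Y)$. The monodromy preserves $C$, so this meridian is central in the fundamental group of the total space. That group surjects onto $\pi_1(\mP_u)$.
\end{proof}

\subsection{Sufficiency}

The $\mu_I$ remain central in the quotient $\pi_1(\mM_u)$ of $\pi_1(\mP_u)$, and we write them additively. A sphere in $\mM_v$ of class $\lambda\in\Lambda$, made transverse to the divisors $Z_{T_I}$, gives the relation
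\[
\sum_I\delta_{T_I}(\lambda)\,\mu_I=0 .
\]
We use four kinds of spheres. Their values come from \eqref{e:values}, and points that are not mentioned stay fixed and general.

\begin{enumerate}[(a)]
\item Suppose $m_i>m_j$ and $j>r$. Let $p_j$ run over $E_i$. Then $e_{ij}=-1$, and $\delta_{T_I}$ is $1$ if $i,j\in I$ and $0$ otherwise.
\item Suppose $j>r$. Let $p_j$ run over a general line. Then $h_j=1$, and $\delta_{T_I}$ is $3$ if $j\in I$ and $0$ otherwise.
\item Suppose $r=0$. Then $\mP_v$ contains the simply connected space of distinct points. So there is a sphere with all $h_j=\frac13$ and all $e_{ij}=0$. It has $\delta_{T_I}=10$.
\item Suppose $m_1>m_3$. Put $p_2,\dots,p_n$ on distinct fibers of the ruling of the blow-up at $p_1$, with $p_2\notin E_1$. By the list in Section 2.1, no Lagrangian root is effective.

Moving $p_3$ along its fiber gives $h_3=e_{13}=1$, so $\delta_{T_I}=2$ if $1,3\in I$. Next, put $p_2,\dots,p_n$ on a line missing $p_1$. This configuration is fixed by a subgroup $\CC^*$, and $\CP^1\subset B\CC^*$ gives a sphere with $h_1=\frac23$, $h_k=-\frac13$ for $k\ge2$, and all $e_{ij}=0$. It has $\delta_{T_I}=-7$ if $1\in I$.
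\end{enumerate}

\begin{lma}\label{l:kill}
If $u\cdot T_1\le0<u\cdot T_2$ and $u$ is not sporadic, then every $\mu_I$ is trivial in $\pi_1(\mM_u)$.
\end{lma}

\begin{proof}
\emph{Case $(\alpha)$.} If $r\le9$ and $m_1>m_{10}$, then (a) for the pair $(1,j)$ kills the meridian of $F-E_j$. Otherwise $r=10$ or $m_1=m_{10}$. In either case $m_9=m_{10}$. So $b=10$, since otherwise $S_9$ would also be in the list, and there is a single meridian $\mu$. If $m_1=m_{10}$, then $r=0$, and (b) and (c) give $3\mu=10\mu=0$. If $r=10$, then $m_1>m_3$, and (d) gives $2\mu=7\mu=0$.

\emph{Case $(\beta)$ with $a\ge1$.} Write $\mu_i$ for the meridian of $S_i$, and put $\sigma=\sum\mu_i$. Applying (a) to the pairs $(1,i)$ gives $\mu_i=\sigma$ for all $i>a$. Each of the following conditions then forces $\sigma=0$.
\begin{itemize}
\item If $m_{a+1}>m_{11}$, then (a) for $(a+1,11)$ gives $\sigma=2\sigma$.
\item If $r=0$, then (b) for $j=1$ and (c) give $3\sigma=10\sigma=0$.
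\item If $3\le r<a$, then (a) for $(1,a)$ gives $\sigma=0$.
\item If $r\ge3$ and $m_1>m_3$, then (d) gives $2\sigma=7\sigma=0$.
\end{itemize}
If none of them holds, we are in case (S3).

\emph{Case $(\beta)$ with $a=0$.} Here $r=0$. The relations are
\[
3(\sigma-\mu_i)=0,\qquad10\sigma=0,\qquad\sigma=\mu_i+\mu_j\ \text{ if }m_i\ne m_j .
\]
Since (S2) fails, $m_1,\dots,m_{11}$ are not all equal. So each $i$ has a partner $j$ with $m_j\ne m_i$, and $3\mu_i=3(\sigma-\mu_j)=0$. Then $3\sigma=0$, so $\sigma=0$. Thus $\mu_i=-\mu_j$ whenever $m_i\ne m_j$.

If the $m_i$ take three or more values, then $2\mu_i=0$, so $\mu_i=0$. If they take two values, with multiplicities $k$ and $11-k$, then $\sigma=0$ gives $(2k-11)\mu_i=0$. Since (S2) fails, $k\not\equiv1\pmod3$. So again $\mu_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Clearly (ii) implies (i), and Section \ref{s:nec} shows that (i) implies (iii). Assume (iii). If $u\cdot T_1>0$, then $\mW(u)=\mW(v)$, and (ii) follows from Proposition \ref{p:inflation}.

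Otherwise apply Proposition \ref{p:cross} with $w_0=v$. Each $A_k$ is some $T_I$, so $\mC_{A_k}$ has one element. The kernel at the $k$-th step is therefore normally generated by the image of $\mu_I$. This loop is contractible in $\mM_u$ by Lemma \ref{l:kill}, hence in $B_N\subset B_k$. So every step is an isomorphism, which proves (ii).

The last assertions follow from Theorem \ref{t:LLW} and the surjectivity of $\rho$. For types $\mathbb D$ and $\mathbb E$, note that $\mW(v)$ contains $\mW(v')$ for a positive $v'$ of type $\mathbb D_4$. By Proposition \ref{p:cross}, $\Tor(v)$ then surjects onto the nontrivial group $\Tor(v')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:equal}]
The class $(1|c^n)$ is reduced of type $\mathbb A$. Inequality \eqref{e:halphen} reads $19c<6$, which is automatic for $n\ge11$. The class is sporadic exactly when $n=11$ and $10c\ge3$. This gives the first claim.

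Let $n=10$ and $c\ge6/19$. Then $u\cdot T_3=9-28c>0$. A class of degree greater than $6$ in $W\cdot T_2$ has area at least $(6-19c)+(1-3c)>0$. So $\mW^+(u)$ consists of the $E_i-E_j$ with $i<j$, the class $T_1$, and the ten permutations of $T_2$.

The root coordinates eliminate the $e_{ij}$. By \eqref{e:three} and a change of basis, $Q(u)$ is the cokernel of
\[
(h_j)\longmapsto\Bigl(3\sum h_j,\,9h_1,\dots,9h_{10}\Bigr)\in\ZZ^{11}.
\]
The image has rank $10$ and index $3^{18}$ in its saturation, and the quotient by it is killed by $9$. The image contains the primitive vector $(10,3,\dots,3)$, so this quotient has at most nine generators. Hence $Q(u)\cong\ZZ\oplus(\ZZ/9)^9$.
\end{proof}

\section{Generation by Lagrangian Dehn twists}\label{s:dehn}

The next lemma is the familiar relation between squared Dehn twists and the Atiyah flop; compare \cite{Kr,Se} and \cite[Section 6]{LLW}.

\begin{lma}\label{l:twist}
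Let $L\subset(X,\w)$ be a Lagrangian sphere whose class, up to sign, is the positive root $\alpha$. Then $\tau_L^2$ or its inverse is represented, up to conjugacy, by a meridian at an $\alpha$-clean point of $\mD_\alpha$.
\end{lma}

\begin{proof}
Replace a Weinstein neighborhood of $L$ by the part of the quadric $z_1^2+z_2^2+z_3^2=t^2$ lying in a small ball, with the restriction of the standard form. For $t$ in a sufficiently small disc, the gluing can be done in a family. The fibers over $t\ne0$ have symplectic class $[\w]$, and the monodromy is $\tau_L^{\pm2}$ \cite[Section 1]{Se}.

A small resolution of the total space turns this family into a smooth $X$-bundle. Give it the integrable structures on the inner part, and a generic tame extension outside. The central fiber resolves an $A_1$ point, so it is tamed. It contains a $(-2)$-curve, whose class is $\alpha$ for one of the two small resolutions.

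Every other compact curve leaves the inner part. So the central fiber is $\alpha$-clean for a generic extension. The $(-2)$-curve has normal bundle $\mathcal O(-1)^{\oplus2}$ in the threefold, which means that the disc is transverse to $\mD_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dehn}]
Let $u^+$ be the normalization of $u-\epsilon v+\epsilon'v_0$, where $0<\epsilon'\ll\epsilon\ll1$. It is reduced and has no Lagrangian roots. By local finiteness and Lemma \ref{l:lattice}(1), $\mW(u^+)$ and $\mW(u)$ contain the same torus classes. So $\mW(u)\setminus\mW(u^+)$ is the set of positive Lagrangian roots of $u$.

Apply Proposition \ref{p:cross} with $w_0=u^+$, together with Lemmas \ref{l:classes} and \ref{l:twist}. The kernel of the surjection $\Tor(u)\to\Tor(u^+)$ is normally generated by squared Dehn twists, and it contains all of them. Conjugates of squared Dehn twists are squared Dehn twists. So they generate $\Tor(u)$ exactly when $\Tor(u^+)$ is trivial.

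The class $u^+$ has type $\mathbb A$ and strictly decreasing $m_i$, so it satisfies neither (S2) nor (S3). It satisfies each of \eqref{e:halphen} and (S1) exactly when $u$ does. Theorem \ref{t:main} completes the proof.
\end{proof}

\end{document}
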